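\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\Kbb}{\mathbb{K}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
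\theoremstyle{plain}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}

\begin{document}

\title[A Congruence Subgroup Theorem without Semisimplicity]
{A Congruence Subgroup Theorem for Topological Field Theories without Semisimplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a congruence subgroup theorem for the torus representation of every
three-dimensional topological field theory over a field, and of every complex modular
category, semisimple or not. In characteristic zero the representation is a sum of tensor
products of congruence representations with algebraic representations of $\SL_2$. In positive
characteristic it is a congruence representation. It follows that there are non-homeomorphic
closed $3$-manifolds on which all topological field theories agree.
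\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A three-dimensional topological quantum field theory (TQFT) in the sense of \cite{Ati} assigns
to the torus a finite-dimensional representation of $\SL_2(\Zbb)$. If the theory comes from a
semisimple modular category, the projective kernel is a congruence subgroup. This was first
conjectured in rational conformal field theory, where an argument by permutation orbifolds was
given in \cite{Ban}. It was proved for semisimple Hopf algebras in \cite{SZ} and for all
semisimple modular categories in \cite{NS}. Funar deduced that such categories fail to
distinguish certain torus bundles \cite{Fun13}, \cite[Theorem~2.5]{Fun23}.

Two problems remain. The first is whether TQFTs as such separate closed $3$-manifolds. The
axioms of \cite{Ati} do not provide a category for the circle, so Funar's theorem does not
decide this. The second is to find the congruence subgroup theorem for non-semisimple modular
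categories. These give projective representations of $\SL_2(\Zbb)$ on their centers \cite{Lyu}
and on all their Hochschild cohomology groups \cite{LMSS}, and the images can be infinite. For
quantum $\mathfrak{sl}_2$ the center is built from representations with finite image and the
standard representation $\Cbb^2$ \cite{Ker}\cite{FGST}. To our knowledge, no general result was
available for either problem. The proofs in \cite{SZ}\cite{NS} apply Galois automorphisms to
Frobenius--Schur indicators, and they need these numbers to be sums of roots of unity.

In this paper we solve both problems. Theorem \ref{main} shows that in characteristic zero all
the representations just mentioned have the form
\[
\bigoplus_{k\geq 0} W_k\otimes \Sym^k(\Kbb^2),
\]
where a congruence subgroup acts trivially on every $W_k$. For a TQFT in positive
characteristic the kernel itself is a congruence subgroup. Hence no TQFT, over any field,
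distinguishes two torus bundles whose monodromies are conjugate in every $\SL_2(\Zbb/n)$
(Theorem \ref{bundles}). For a modular category we bound the level by the order of the
semisimple part of the twist (Theorem \ref{modular}), and we show that terms with $k>0$ occur in
the center exactly if the category is not semisimple (Proposition \ref{ss}).

Our argument has parallels with two ideas in the equivariant string-net construction of
\cite{DST}. The first is to sort string-nets by the $G$-bundle they determine
and to let $G$ act through cylinders. For $G=\Zbb$, a simple curve on the torus determines a
bundle $(m,l)\in\Zbb^2$, and cutting the torus open turns the curve into the $l$-th power of a
single cylinder with $m$ strands. The second idea is to reduce a statement about all
triangulations to the flip, which involves only three incoming strands. The absolute Galois
group of $\Qbb$ acts on profinite braids by modifying this flip \cite{Dri}\cite{IM}, and it
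conjugates our cylinder to a power of itself. One condition on three strands therefore gives a
symmetry of the cylinder for all $m$ at once. This symmetry replaces the Galois symmetry of
indicators.

Galois actions on ribbon categories and knots were studied before in \cite{KT}\cite{Fur}. The
strategy of varying $l$ for fixed $m$ is that of \cite{SZ}\cite{NS}, and the fractional twists
in Proposition \ref{fractional} are modelled on \cite{RJ}. Surfaces of higher genus and theories
with infinite-dimensional state spaces are outside the scope of our results.

Section 2 collects facts on modular categories. In section 3 we isolate the property which they
share with TQFTs. Section 4 contains the main technical tool, Theorem \ref{rotation}. In section
5 we prove the congruence subgroup theorem, and in section 6 we apply it. Two algebraic lemmas
are proved in the appendix.

\subsection{Miscellaneous Notation}

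Throughout, $\Kbb$ is a field. Modular categories are taken over $\Kbb=\Cbb$. We write
$\Gamma=\SL_2(\Zbb)$ and $\Gamma(n)$ for the kernel of $\Gamma\to\SL_2(\Zbb/n)$. The Dehn twist
along a primitive vector $v\in\Zbb^2$ is
\[
\tau_v(x)=x+\det(x,v)\,v .
\]
We have $\tau_{-v}=\tau_v$ and $g\tau_vg^{-1}=\tau_{gv}$, and $\tau_{(1,0)},\tau_{(0,1)}$
generate $\Gamma$.

We identify $T^2\times[0,1]$ with the solid torus $D^2\times S^1$ minus a neighborhood of its
core. The inner boundary is incoming. The class $(m,l)$ consists of $m$ longitudes and $l$
meridians. Let $K_v$ be the simple closed curve of class $v$ on the middle torus, with framing
$+1$ relative to this torus. Surgery on $K_v$ gives the mapping cylinder of $\tau_v^{\pm1}$, with
a sign independent of $v$. We orient the meridian so that the sign is $+$.

The braid group $B_n$ has generators $s_1,\dots,s_{n-1}$ and pure subgroup $P_n$. Braids carry
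the blackboard framing, given by a constant vector field on the disk. A \textit{cabling}
$P_r\to P_n$ is a homomorphism which replaces each strand by a block of parallel strands and adds
straight strands on the right.

\section{Categorical Preliminaries}

\subsection{Modular Categories}

A \textit{modular category} $\Ccal$ is a finite ribbon category over $\Cbb$ with non-degenerate
braiding. It need not be semisimple. Some power of its twist $\theta$ is unipotent \cite{Eti}.

We recall the following from \cite{Lyu}\cite{KL}. The coend $L=\int^X X^*\otimes X$, with
structure maps $\iota_X:X^*\otimes X\to L$, is a Hopf algebra in $\Ccal$ with a two-sided integral
$\Lambda:\one\to L$. An element $z\in\End(\id_\Ccal)$ acts on $L$ through
$\id_{X^*}\otimes z_X$, and $z\mapsto z\Lambda$ is a bijection from $\End(\id_\Ccal)$ to
$\mathrm{Hom}(\one,L)$. The action of $\theta$ is denoted $\Tcal$. There is a second automorphism
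$\Scal$ of $L$ with $(\Scal\Tcal)^3\propto\Scal^2$ and $\Scal^4\propto\theta_L^{-1}$, where
$\propto$ means equality up to a non-zero scalar. We put
\[
F^j=\Ext^j_\Ccal(\one,L).
\]
This is the $j$-th Hochschild cohomology group of $\Ccal$. By naturality $\theta_L$ acts
trivially on it, so $\Scal$ and $\Tcal$ define a projective representation of $\Gamma$ on $F^j$,
cf.\ \cite{LMSS}.

Composing $\iota_X$ with the coevaluation $\one\to X^*\otimes X$ gives the character
$\chi_X\in F^0$. Characters define an injective linear map $\Gr(\Ccal)\otimes\Cbb\to F^0$ on the
Grothendieck ring \cite{Shi}.

\subsection{Graphical Calculus}\label{calculus}

We draw the solid torus as a cube with a $1$-handle on its top face. Let $Q$ be an oriented
framed link in it, with $k$ components. A \textit{tether} is a band which joins a component to the
bottom face. Choose a tether for each component, cut the components open along the tethers, and
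color them by objects $X_1,\dots,X_k$. The tangle in the cube is then a morphism
$\bigotimes_i(X_i^*\otimes X_i)\to Y^*\otimes Y$, where $Y$ is the product of the colors running
through the handle. Its composite with $\iota_Y$ is dinatural in each $X_i$, so it defines
\[
e_Q:L^{\otimes k}\to L .
\]
We use the standard properties of this calculus \cite{Lyu}\cite{KL}\cite{Hab}. The morphism $e_Q$
is an isotopy invariant of the tethered link. Replacing a component by a link in its tubular
neighborhood corresponds to composition. Inserting $\chi_X$ for a component amounts to coloring it
by $X$. If $\Lambda$ is inserted for a component, the other components may be slid over it.

\begin{lem}\label{tether}
For $\psi_1\in F^j$ and $\psi_2,\dots,\psi_k\in F^0$, the class
$e_Q\circ(\psi_1\otimes\dots\otimes\psi_k)\in F^j$ does not depend on the tethers.
\end{lem}

\begin{proof}
We change one tether at a time and omit the other tensor factors from the notation. Let $a_0$ be
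the old tether and $a$ the new one, with morphisms $e_0$ and $e$. We may assume that they are
disjoint and end next to each other. Push a finger of $a$, near its end, along $a_0$ down to the
bottom face. Now $a$ consists of an arc with both ends near the bottom, followed by a cup,
followed by $a_0$.

Add this arc, colored by an object $W$, to the link tethered by $a_0$. We get morphisms
$\eta_W:W\otimes L\otimes W^*\to L$, dinatural in $W$, with $\eta_\one=e_0$. For every
$\psi:W\to L$, dinaturality gives
\begin{equation}\label{dinat}
\eta_L\circ(\id_L\otimes\coev_L)\circ\psi
=\eta_W\circ(\id_W\otimes\psi\otimes\id_{W^*})\circ(\id_W\otimes\coev_W).
\end{equation}
For $\psi=\iota_X$ the right side is $e\circ\iota_X$, by the description of $a$. Hence
$e=\eta_L\circ(\id_L\otimes\coev_L)$.

By duality $\eta$ is a natural transformation between exact functors of $W$. It therefore extends
degreewise to the rigid monoidal category $D^b(\Ccal)$, and \eqref{dinat} holds there. A class
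$\psi\in F^i$ is a morphism $W\to L$ with $W=\one[-i]$. For this $W$ the morphism $\eta_W$ is
determined by $\eta_\one=e_0$. So $e\circ\psi$ is the same for all $a$. Taking $a$ parallel to
$a_0$ shows that it equals $e_0\circ\psi$.
\end{proof}

Thus a link in $T^2\times[0,1]$ with colors in $F^0$ acts on $F^j$: we add the core and color it by
the argument. Stacking of links corresponds to composition. Let $C_v(\chi)$ be the operator of the
simple curve of class $v$ with surface framing and color $\chi\in F^0$. The operator of $K_v$ with
color $\Lambda$ is $D_v=C_v(\Tcal\Lambda)$. Moving a curve past $K_u$ by handle slides gives
\[
D_u\,C_v(\chi)=C_{\tau_uv}(\chi)\,D_u .
\]
Sliding the core over $K_v$ gives $D_{(0,1)}\propto\Tcal^{-1}$ and
$D_{(1,0)}\propto\Tcal\Scal\Tcal$. This is the usual description of the projective representation
by Dehn twists \cite{Lyu}\cite{DGGPR}.

Since $H^2(\Gamma,\Cbb^\times)=0$, there is a linear lift $\rho_j:\Gamma\to\GL(F^j)$ with
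$\rho_j(\tau_u)\propto D_u$ for $u=(1,0),(0,1)$. These two twists generate $\Gamma$, and $\Gamma$
is transitive on primitive vectors. Hence
\begin{equation}\label{covariance}
\rho_j(g)\,C_v(\chi)\,\rho_j(g)^{-1}=C_{gv}(\chi),\qquad D_v=\gamma\,\rho_j(\tau_v),
\end{equation}
with $\gamma\in\Cbb^\times$ independent of $v$.

\section{TQFTs and Topological Representations}

For $m\geq2$ let $B'_{m+1}\subset B_{m+1}$ be the set of braids whose permutation is an $m$-cycle.
The closure of $b\in B'_{m+1}$ in the solid torus has a long component and a short one, and the
short one is isotopic to the core. Removing it leaves a knot in $T^2\times[0,1]$. Let $K(b,n)$ be
this knot, with its blackboard framing changed by $n\in\Zbb$. It only depends on $n$ and the
conjugacy class of $b$.

\begin{defn}\label{topological}
A finite-dimensional representation $\rho:\Gamma\to\GL(V)$ over $\Kbb$ is \textit{topological} if
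there is an isotopy invariant $K\mapsto\la K\ra\in\End(V)$ of oriented framed knots in
$T^2\times[0,1]$ such that the following holds.
\begin{enumerate}[label=\roman*)]
\item $\la K_v\ra=\rho(\tau_v)$ for all primitive $v$.
\item Some positive power of $\rho(\tau_v)$ is unipotent.
\item For each $r$ there is a finite-dimensional representation $\pi_r$ of $P_r\times\Zbb$ with
this property: for every $m\geq2$, every $b\in B'_{m+1}$ and every cabling $c:P_r\to P_{m+1}$ there
is a linear map $\varphi$ such that
\[
\la K(c(w)b,n)\ra=\varphi\big(\pi_r(w,n)\big)\qquad\text{for all }(w,n)\in P_r\times\Zbb .
\]
\end{enumerate}
\end{defn}

The point of iii) is that $\pi_r$ does not depend on the sizes of the blocks.

A \textit{TQFT} is a symmetric monoidal functor $\Zcal$ from the category of closed oriented
surfaces and oriented bordisms to $\Kbb$-vector spaces. Its state spaces are finite-dimensional by
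duality. We make no further assumption.

\begin{prop}\label{tqft}
For every TQFT $\Zcal$, the representation $\rho$ of $\Gamma$ on $\Zcal(T^2)$ is topological.
\end{prop}

\begin{proof}
Let $\la K\ra$ be the value of $\Zcal$ on the bordism obtained by surgery on $K$. Then i) holds.

For ii), take an annular neighborhood of the curve $v$ in the middle torus, remove three disks and
thicken. This gives a handlebody $H$ of genus $4$. A boundary curve of the annulus is
non-separating in $\partial H$. Let $t$ be the Dehn twist of $\partial H$ along it. For a suitable
direction of $t$, regluing $H$ by $t^n$ gives the mapping cylinder of $\tau_v^n$. So a fixed linear
map sends $\Zcal(t)^n$ to $\rho(\tau_v)^n$ for all $n$. Every eigenvalue of $\rho(\tau_v)$ is
therefore an eigenvalue of $\Zcal(t)$.

The latter are roots of unity by a well-known argument, cf.\ \cite{AS}. The mapping class group of
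the surface of genus $3$ with two boundary circles is perfect \cite{Kor}. It acts on
$\Zcal(\partial H)$, and a central element acts as $\Zcal(t)$. Hence it preserves each generalized
eigenspace of $\Zcal(t)$ over $\overline\Kbb$ and acts there with determinant one.

For iii), note that the exterior of the closed braid $b$ fibers over the circle. In one fiber
choose a disk with $r$ holes, each hole surrounding one block of $c$. Its thickening is a
handlebody $H_r$ of genus $r$. Moving the holes by translations along $w\in P_r$ defines a mapping
class of $\partial H_r$ supported on the top face. Now remove $H_r$ and the surgery solid torus
from the bordism for $K(b,0)$. The bordism for $K(c(w)b,n)$ is obtained by gluing them back, the
first by $w$ and the second by the $n$-th power of a meridional twist. So we can take for $\pi_r$
the resulting representation on $\Zcal(\partial H_r)\otimes\Zcal(T^2)$.
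\end{proof}

\begin{prop}\label{cat}
For every modular category $\Ccal$ and every $j\geq0$, the representation $\rho_j$ on $F^j$ is
topological.
\end{prop}

\begin{proof}
Let $\la K\ra$ be $\gamma^{-1}$ times the operator of $K$ with color $\Lambda$. Then i) is
\eqref{covariance}. The operator $\rho_j(\tau_{(0,1)})$ is a scalar multiple of $\Tcal^{-1}$, whose
eigenvalues are roots of unity. Its determinant is a root of unity, since
$\Gamma^{\mathrm{ab}}=\Zbb/12$. Thus the scalar is a root of unity as well, and ii) follows.

For iii), choose the tethers away from the part of the braid where $c(w)$ is inserted. Then $w$
enters the construction of section \ref{calculus} linearly, through its action on a product
$Y_1\otimes\dots\otimes Y_r$. Let $P$ be a projective generator of $\Ccal$. Each $Y_i$ is a quotient
of a sum of copies of $P$. So an element of $\Cbb[P_r]$ which vanishes on $P^{\otimes r}$ vanishes
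on all such products. The integer $n$ enters linearly through the color $\Tcal^n\Lambda\in F^0$.
Hence we can take $\pi_r=\End(P^{\otimes r})\otimes F^0$.
\end{proof}

\section{Galois Symmetry of Cylinders}

Let $\varepsilon\in B_{m+1}$ be the braid which fixes the center of the disk and rotates $m$
equidistant points around it by $2\pi/m$, in the direction of the meridian. Its moving strands lie
on a cylinder. For $l$ prime to $m$, the long component of the closure of $\varepsilon^l$ is the
simple curve of class $(m,l)$. The radial vector turns $l$ times along this curve, so
\begin{equation}\label{torusknot}
K_{(m,l)}=K(\varepsilon^l,\,1+\kappa l)
\end{equation}
for a fixed sign $\kappa$.

Put $y_i=s_{i-1}\cdots s_1s_1\cdots s_{i-1}$ for $2\leq i\leq m+1$. These braids commute, and
$\varepsilon^m=(y_2\cdots y_{m+1})^{\pm1}$ is a full twist. For $2\leq i\leq m$ let
$c_i:P_3\to P_{m+1}$ be the cabling with blocks of sizes $i-1,1,1$. Its image contains $y_i$,
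$s_i^2$ and $y_{i+1}$.

We need two facts about $G_\Qbb=\mathrm{Gal}(\overline\Qbb/\Qbb)$. Let
$\lambda:G_\Qbb\to\widehat\Zbb^\times$ be the cyclotomic character. The geometric fundamental group
of $\mathbb{P}^1\smallsetminus\{0,1,\infty\}$ is the free profinite group $\widehat F_2$ on $x,y$.
For the standard tangential base point, $\sigma\in G_\Qbb$ acts on it by
\[
x\mapsto x^{\lambda(\sigma)},\qquad y\mapsto f_\sigma^{-1}y^{\lambda(\sigma)}f_\sigma ,
\]
where $f_\sigma=f_\sigma(x,y)$ lies in the closed commutator subgroup.
\begin{itemize}
\item[\textbf{G1:}] \cite{Dri}\cite{IM} The group $\widehat B_n$ is the geometric fundamental group
of the $\Qbb$-variety of monic polynomials of degree $n$ with distinct roots. The outer action of
$\sigma$ on it is represented by the automorphism
\[
s_1\mapsto s_1^{\lambda(\sigma)},\qquad
s_i\mapsto f_\sigma(y_i,s_i^2)^{-1}\,s_i^{\lambda(\sigma)}\,f_\sigma(y_i,s_i^2)\quad(i\geq2).
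\]
\item[\textbf{G2:}] \cite[Exp.~XIII]{SGA} An inertia group $I_p\subset G_\Qbb$ at a prime $p$ acts
by inner automorphisms on the maximal prime-to-$p$ quotient $\widehat F_2^{(p')}$ of
$\widehat F_2$.
\end{itemize}
Recall also that $\lambda(I_p)$ is the factor $\Zbb_p^\times$ of $\widehat\Zbb^\times$.

\begin{lem}\label{inertia}
For $\sigma\in I_p$ the image of $f_\sigma$ in $\widehat F_2^{(p')}$ is trivial.
\end{lem}

\begin{proof}
In this quotient $x^{\lambda(\sigma)}=x$ and $y^{\lambda(\sigma)}=y$. By \textbf{G2} there is $g$
with $gxg^{-1}=x$ and $gyg^{-1}=f_\sigma^{-1}yf_\sigma$. The centralizer of a free generator is the
closed subgroup which it generates \cite[Theorem~9.1.12]{RZ}. Hence $g=x^a$ and $f_\sigma g=y^b$.
Abelianizing $f_\sigma=y^bx^{-a}$ gives $a=b=0$.
\end{proof}

\begin{theo}\label{rotation}
Let $m\geq3$ be odd and let $e\geq1$ be prime to $m$. Let $\phi:B_{m+1}\to G$ be a surjection onto a
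finite group, such that the order of $\phi(c_i(P_3))$ divides $e$ for $2\leq i\leq m$. If $l,l'$ are
prime to $m$ and $l\equiv l'\pmod e$, then $\phi(\varepsilon^l)$ and $\phi(\varepsilon^{l'})$ are
conjugate in $G$.
\end{theo}

\begin{proof}
Extend $\phi$ to $\widehat B_{m+1}$. Let $p$ divide $m$ and let $\sigma\in I_p$. By Lemma
\ref{inertia}, $\phi$ kills every $f_\sigma(y_i,s_i^2)$. The order of each $\phi(s_i)$ divides $2e$,
which is prime to $p$, so $\phi(s_i)^{\lambda(\sigma)}=\phi(s_i)$. Thus $\phi\circ\sigma=\phi$ for
the automorphism in \textbf{G1}.

The map $t\mapsto X(X^m-t)$ from the multiplicative group to the variety in \textbf{G1} is defined
over $\Qbb$. It sends a generator of the geometric fundamental group $\widehat\Zbb(1)$ to a
conjugate of $\varepsilon$. Therefore $\sigma(\varepsilon)$ is conjugate to
$\varepsilon^{\lambda(\sigma)}$ in $\widehat B_{m+1}$. It follows that $\phi(\varepsilon)$ is
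conjugate to $\phi(\varepsilon)^\mu$ for all $\mu\in\Zbb_p^\times$, and then for all $\mu$ in the
subgroup $\prod_{p\mid m}\Zbb_p^\times$ of $\widehat\Zbb^\times$.

Choose such a $\mu$ with $\mu l\equiv l'\pmod m$. As $\mu\equiv1\pmod e$, we have
$\mu l\equiv l'\pmod{me}$. Finally $\phi(\varepsilon)^{me}=1$, because the $\phi(y_i)$ commute and
have orders dividing $e$.
\end{proof}

\begin{rem}
The order of $G$ is arbitrary. The hypothesis only concerns three blocks of strands, so it can be
checked in the single representation $\pi_3$.
\end{rem}

To produce finite groups we specialize to finite fields. The following lemma is proved in the
appendix.

\begin{lem}\label{special}
Let $R_0\subset\Kbb$ be a finitely generated subring and $d\geq1$. There is a constant $C$ with the
following property. Let $m>1$ have no prime factor $\leq C$, let $R_0\subset R\subset\Kbb$ be a
finitely generated ring and let $0\neq z\in R$. Then there are a prime $\ell$ and a homomorphism
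$R\to\overline\Fbb_\ell$ which does not kill $z$ and maps $R_0$ into a finite field $\Fbb$ such that
$\ell\cdot|\GL_d(\Fbb)|$ is prime to $m$.
\end{lem}

\section{The Congruence Subgroup Theorem}

\subsection{Fractional Dehn Twists}

Let $\rho:\Gamma\to\GL(V)$ be topological and write $t_v=\rho(\tau_v)$. Let $d=\dim\pi_3$, and let
$R_0$ be the ring generated by the matrix entries of $\pi_3$ in some basis. It is finitely generated,
since the group $P_3\times\Zbb$ is. Take $C$ from Lemma \ref{special}.

We fix a positive multiple $M$ of $12$ and of all primes $\leq C$, such that $t_v^M$ is unipotent. In
characteristic zero put $\nu_v=\frac1M\log t_v^M$. In positive characteristic we enlarge $M$ so that
$t_v^M=1$, and every expression $\exp(s\nu_v)$ below is to be read as $1$.

\begin{prop}\label{fractional}
Let $m$ be prime to $M$, and let $l\equiv l'\pmod M$ be prime to $m$. Then
\begin{equation}\label{frac}
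t_{(m,l')}=\exp(s\nu_{(0,1)})\;t_{(m,l)}\;\exp(-s\nu_{(0,1)}),\qquad s=\frac{l'-l}{m}.
\end{equation}
\end{prop}

\begin{proof}
Write $U=t_{(0,1)}$ and $\nu=\nu_{(0,1)}$. For all $k\in\Zbb$ we have
\begin{equation}\label{integer}
t_{(m,l+km)}=U^kt_{(m,l)}U^{-k}.
\end{equation}
This settles $m=1$. Since $t_{-v}=t_v$, we may assume that $m>1$. Then $m$ is odd.

\textit{Step 1: a finite-dimensional representation.} Let $\mathcal G=B_{m+1}\times\Zbb$. Define
$\Psi(b,n)=\la K(b,n)\ra$ for $b\in B'_{m+1}$ and $\Psi(b,n)=0$ otherwise, and extend $\Psi$ linearly
to $\Kbb[\mathcal G]$. It is a class function, so
\[
J=\{a\in\Kbb[\mathcal G]\;:\;\Psi(ag)=0\text{ for all }g\in\mathcal G\}
\]
is a two-sided ideal. By Definition \ref{topological} iii), every cabling maps the kernel of $\pi_r$
on $\Kbb[P_r\times\Zbb]$ into $J$. Applied to the identity of $P_{m+1}$, which has finite index in
$B_{m+1}$, this shows that $\Kbb[\mathcal G]/J$ is finite-dimensional.

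Let $\beta$ be the representation of $\mathcal G$ on $\Kbb[\mathcal G]/J$ by left multiplication.
Since $\Psi$ vanishes on $J$, and by the above property of the cablings $c_i$, there are linear maps
$\varphi_0,\varphi_2,\dots,\varphi_m$ with
\begin{equation}\label{linear}
\Psi(g)=\varphi_0(\beta(g)),\qquad \beta(c_i(w),n)=\varphi_i(\pi_3(w,n)).
\end{equation}

\textit{Step 2: specialization.} Suppose that some matrix entry $z$ of the difference of the two
sides of \eqref{frac} is non-zero. Let $R\supset R_0$ be a finitely generated subring of $\Kbb$ which
contains the matrix entries of $\rho$, of $\beta$ and of the maps in \eqref{linear}. In characteristic
zero we also include $1/m$, $1/(\dim V)!$ and the entries of $\nu$. Then $z\in R$. Choose
$R\to\overline\Fbb_\ell$ as in Lemma \ref{special} and denote it by a bar. The number
$e=\ell\cdot|\GL_d(\Fbb)|$ is prime to $m$.

The group $\bar\beta(\mathcal G)$ is finite, because the image of $R$ is a finite field. By
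\eqref{linear}, $\bar\beta(c_i(P_3)\times\Zbb)$ is a quotient of
$\bar\pi_3(P_3\times\Zbb)\subset\GL_d(\Fbb)$. So its order divides $e$, and in particular
$\bar\beta(1,e)=1$. Let $l_1\equiv l_2\pmod e$ be prime to $m$. By Theorem \ref{rotation}, the elements
$\bar\beta(\varepsilon^{l_1},1+\kappa l_1)$ and $\bar\beta(\varepsilon^{l_2},1+\kappa l_2)$ are
conjugate in $\bar\beta(\mathcal G)$. The class function $\bar\Psi$ factors through $\bar\beta$, so
\eqref{torusknot} gives
\begin{equation}\label{periodic}
\bar t_{(m,l_1)}=\bar t_{(m,l_2)}.
\end{equation}

\textit{Step 3: comparison.} Choose $h\in\Zbb$ with $mh\equiv(l'-l)/M\pmod e$ and put $k=Mh$. Then
$l+km\equiv l'\pmod e$. By \eqref{integer} and \eqref{periodic},
\[
\bar t_{(m,l')}=\bar U^k\,\bar t_{(m,l)}\,\bar U^{-k}.
\]
If $\Kbb$ has positive characteristic, then $U^k=1$. Otherwise $U^k=\exp(k\nu)$, and
$k\equiv s\pmod\ell$ because $\ell$ divides $e$. In both cases the two sides of \eqref{frac} have the
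same reduction. This contradicts $\bar z\neq0$.
\end{proof}

\subsection{Structure of the Representation}

We need one group-theoretic fact, whose proof is in the appendix.

\begin{lem}\label{commutator}
If $12$ divides $M$, then $[\Gamma,\Gamma(M)]$ contains $\Gamma(2M)$.
\end{lem}

\begin{theo}\label{main}
Let $\rho:\Gamma\to\GL(V)$ be a topological representation.
\begin{enumerate}[label=\roman*)]
\item If $\Kbb$ has positive characteristic, the kernel of $\rho$ is a congruence subgroup.
\item If $\Kbb$ has characteristic zero, then $\rho(g)=\rho_{\mathrm{fin}}(g)\rho_{\mathrm{alg}}(g)$.
Here $\rho_{\mathrm{alg}}$ is an algebraic representation of $\SL_2$, and $\rho_{\mathrm{fin}}$ is a
representation of $\Gamma$ which commutes with it and whose kernel is a congruence subgroup.
Equivalently, $V\cong\bigoplus_kW_k\otimes\Sym^k(\Kbb^2)$ with congruence representations $W_k$.
\end{enumerate}
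\end{theo}

\begin{proof}
Let $(a,b)$ be the first column of $g\in\Gamma(M)$. Then $a\equiv1$ and $b\equiv a-1\equiv0$ modulo
$M$, and $(a,a-1)=\tau_{(1,1)}^{a-1}(1,0)$. Proposition \ref{fractional} with $m=a$, $l=a-1$ and $l'=b$
gives
\begin{equation}\label{rational}
\Ad\rho(g)\,t_{(1,0)}=t_{(a,b)}
=\Ad\Big(\exp\big(\tfrac{b-a+1}{a}\,\nu_{(0,1)}\big)\exp\big((a-1)\,\nu_{(1,1)}\big)\Big)\,t_{(1,0)} .
\end{equation}
For $v=h(1,0)$ with $h\in\Gamma$ we have
\begin{equation}\label{transport}
\Ad\rho(g)\,t_v=\Ad\rho(h)\,\Ad\rho(h^{-1}gh)\,t_{(1,0)} .
\end{equation}
Let $\Acal\subset\End(V)$ be the span of $\rho(\Gamma)$. As an algebra it is generated by the $t_v$.

In positive characteristic, \eqref{rational} and \eqref{transport} say that $\rho(\Gamma(M))$ is
central in $\Acal$. Lemma \ref{commutator} then gives i).

Now let $\Kbb$ have characteristic zero. By the same formulas, the action of $\Gamma(M)$ on $\Acal$ by
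conjugation is the restriction of a rational map $\alpha$ from $\SL_2$ to $\End(\Acal)$, which is
regular at every point of $\Gamma(M)$. The group $\Gamma(M)$ is Zariski dense in $\SL_2$. Hence
$\alpha(gx)=\alpha(g)\alpha(x)$ as rational maps in $x$, for each $g\in\Gamma(M)$. The proper closed
set on which $\alpha$ is not regular is therefore stable under $\Gamma(M)$, and so it is empty. By
density again, $\alpha$ is an algebraic representation of $\SL_2$ on $\Acal$.

The elements $\log\tau_v$ span $\mathfrak{sl}_2$. From $\alpha(\tau_v^{Mk})=\Ad\exp(Mk\nu_v)$ for all
$k\in\Zbb$ we get $d\alpha(\log\tau_v)=\ad\,\nu_v$. So $d\alpha$ takes values in the inner derivations
of $\Acal$. The Lie algebra $\Acal$ is a central extension of its algebra of inner derivations. By
Whitehead's lemmas there is a unique Lie homomorphism $\xi:\mathfrak{sl}_2\to\Acal$ with
$\ad\circ\xi=d\alpha$. It integrates to an algebraic representation $\rho_{\mathrm{alg}}$ of $\SL_2$ on
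$V$, with values in $\Acal$ and with $\Ad\rho_{\mathrm{alg}}=\alpha$.

Let $h\in\Gamma$. The identity $\Ad\rho(h)\,\alpha(x)\,\Ad\rho(h)^{-1}=\alpha(hxh^{-1})$ holds for
$x\in\Gamma(M)$, hence for all $x$. By the uniqueness of $\xi$,
\[
\rho(h)\,\rho_{\mathrm{alg}}(x)\,\rho(h)^{-1}=\rho_{\mathrm{alg}}(hxh^{-1}).
\]
Thus $\rho_{\mathrm{fin}}(h)=\rho_{\mathrm{alg}}(h)^{-1}\rho(h)$ commutes with $\rho_{\mathrm{alg}}$,
and it follows that $\rho_{\mathrm{fin}}$ is a representation. For $g\in\Gamma(M)$ we have
$\Ad\rho(g)=\alpha(g)=\Ad\rho_{\mathrm{alg}}(g)$ on $\Acal$, so $\rho_{\mathrm{fin}}(g)$ is central in
$\Acal$. By Lemma \ref{commutator}, $\rho_{\mathrm{fin}}$ is trivial on $\Gamma(2M)$. The $W_k$ are the
multiplicity spaces of $\rho_{\mathrm{alg}}$.
\end{proof}

\section{Applications}

\subsection{Torus Bundles}

Let $M_A$ be the oriented torus bundle over the circle with monodromy $A\in\Gamma$.

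\begin{theo}\label{bundles}
Let $\Zcal$ be a three-dimensional TQFT over any field. Then $\Zcal(T^2)$ has the form described in
Theorem \ref{main}. If $A,A'\in\Gamma$ are conjugate in $\SL_2(\Zbb/n)$ for all $n$, then
$\Zcal(M_A)=\Zcal(M_{A'})$. In particular, the bundles with monodromies
\[
A=\begin{pmatrix}1&15\\15&226\end{pmatrix},\qquad A'=\begin{pmatrix}16&75\\45&211\end{pmatrix}
\]
are not homeomorphic, but every TQFT takes the same value on them.
\end{theo}

\begin{proof}
The first claim follows from Proposition \ref{tqft}. The value $\Zcal(M_A)$ is the trace of $A$ on
$\Zcal(T^2)$. Matrices which are conjugate modulo every $n$ have equal traces in all congruence
representations. They also have equal traces in $\Zbb$, hence on every $\Sym^k(\Kbb^2)$. This gives the
second claim.

Pairs of this kind are known \cite{Fun13}; we check the given one for completeness. A matrix in $\SL_2$
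is determined by its trace and by the form $x\mapsto\det(x,Ax)$. Both traces are $227$, and the forms
are $15q$ and $15q'$ with
\[
q=x^2+15xy-y^2,\qquad q'=3x^2+13xy-5y^2 .
\]
Both $q$ and $q'$ have the prime discriminant $229$. The form $q'$ represents $1$ over every $\Zbb_p$.
For $p\neq229$ this holds because $q'$ is non-degenerate modulo $p$, and for $p=229$ because $3$ is a
square. So $q'$ is $\SL_2(\Zbb_p)$-equivalent to $q$, and $A,A'$ are conjugate in every
$\SL_2(\Zbb/n)$.

If $M_A$ and $M_{A'}$ were homeomorphic, $A'$ would be conjugate to $A^{\pm1}$ in $\GL_2(\Zbb)$. Then
$q'$ would represent $\pm1$ over $\Zbb$, so it would be properly equivalent to
$\pm x^2+15xy\mp y^2$. These two forms make up a complete cycle of reduced forms. As $q'$ is reduced and
not in this cycle, that is impossible.
\end{proof}

\subsection{Non-Semisimple Modular Categories}

\begin{theo}\label{modular}
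Let $\Ccal$ be a modular category, and let $N\geq1$ be minimal such that $\theta^N$ is unipotent. For
every $j\geq0$, the projective representation of $\Gamma$ on $F^j$ is the product of an algebraic
representation of $\SL_2(\Cbb)$ and a commuting projective representation of $\SL_2(\Zbb/N)$. Its linear
lifts are completely reducible.
\end{theo}

\begin{proof}
By Proposition \ref{cat}, Theorem \ref{main} applies to every lift $\rho_j$. The product of
$\rho_{\mathrm{fin}}(\tau_v)$ and $\rho_{\mathrm{alg}}(\tau_v)$ is the Jordan decomposition of
$\rho_j(\tau_v)$, and $\Tcal^N$ is unipotent. Hence $\rho_{\mathrm{fin}}(\tau_v)^N$ is a scalar. So the
projective kernel of $\rho_{\mathrm{fin}}$ is a congruence subgroup containing all $\tau_v^N$. By
Wohlfahrt's theorem \cite{Woh}, such a subgroup contains $\Gamma(N)$. Finally, $\rho_j$ agrees with
$\rho_{\mathrm{alg}}$ on a Zariski dense subgroup of finite index, so it is completely reducible.
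\end{proof}

For semisimple $\Ccal$ this recovers the congruence subgroup theorem of \cite{NS}. In all other cases the
algebraic factor is needed.

\begin{prop}\label{ss}
The factor $\rho_{\mathrm{alg}}$ on $F^0$ is trivial if and only if $\Ccal$ is semisimple.
\end{prop}

\begin{proof}
If $\Ccal$ is semisimple, then $\Tcal$ is diagonalizable, so $\rho_{\mathrm{alg}}$ is trivial. Conversely,
assume that $\rho_{\mathrm{alg}}$ is trivial. Then $\Gamma(N)$ acts on $F^0$ by scalars. The unipotent
operator $\Tcal^N$ is thus the identity, and $\theta^N=1$ because $z\mapsto z\Lambda$ is injective.

Choose a prime $p\equiv1\pmod N$. The vector $(p,N)$ is the first column of an element of $\Gamma(N)$. By
\eqref{covariance}, every object $X$ satisfies
\[
C_{(p,N)}(\chi_X)\,\chi_\one=C_{(1,0)}(\chi_X)\,\chi_\one=\chi_X .
\]
Let $E$ be the automorphism of $Y=X^{\otimes p}$ given by the rigid rotation through $2\pi/p$, so that
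$E^p=\theta_Y^{\pm1}$. The left side above is the closure of $E^N$ in the solid torus. Since
$(E^N)^p=1$, it equals $\sum_\zeta\zeta\,\chi_{Y_\zeta}$, where $\zeta$ runs through the $p$-th roots of
unity and $Y_\zeta$ is the $\zeta$-eigenobject of $E^N$. Hence $\sum_\zeta\zeta\,[Y_\zeta]=[X]$ in
$\Gr(\Ccal)\otimes\Zbb[e^{2\pi i/p}]$.

Reducing modulo $1-e^{2\pi i/p}$ gives $[X]^p\equiv[X]\pmod p$. So the Frobenius map of the commutative
ring $\Gr(\Ccal)/p$ is the identity, and this ring is a product of copies of $\Fbb_p$. The discriminant
of $\Gr(\Ccal)$ is therefore non-zero, and $\Gr(\Ccal)\otimes\Cbb$ is semisimple. By \cite{GR}, a
modular category over $\Cbb$ with this property is semisimple.
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{special} and \ref{commutator}}

\begin{proof}[Proof of Lemma \ref{special}]
We use Noether normalization. In characteristic zero there is $h\geq1$ such that $R_1=R_0[1/h]$ is a
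finite module over a polynomial ring $S=\Zbb[1/h][x_1,\dots,x_r]$. In characteristic $\ell$ the ring
$R_1=R_0$ is a finite module over some $S=\Fbb_\ell[x_1,\dots,x_r]$. Let $n$ be the size of a generating
set of this module. Put $C=dn+1$ in the first case and $C=\ell^{dn}$ in the second.

By \cite[Proposition~5.23]{AM} there is $0\neq y\in R_0$ such that every homomorphism from $R_0$ to an
algebraically closed field which does not kill $y$ extends to one on $R$ which does not kill $z$. By
integrality, $y$ divides a non-zero $a\in S$ in $R_1$.

In characteristic zero, let $q=\ell$ be a large prime which is a primitive root modulo every prime
$p\mid m$. It exists by Dirichlet's theorem. In characteristic $\ell$, let $q=\ell^k$ for a large prime
$k>m$, so that $q$ and $\ell$ have the same order modulo every $p\mid m$. In both cases $\ell$ is prime
to $m$, and the order of $q$ modulo each $p\mid m$ exceeds $dn$.

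Since $q$ is large, there is a homomorphism $S\to\Fbb_q$ which does not kill $a$. Extend it to
$R_1\to\overline\Fbb_\ell$. The extension does not kill $y$, and its image lies in $\Fbb=\Fbb_{q^f}$ for
some $f\leq n$. The order of $\GL_d(\Fbb)$ is a power of $\ell$ times $\prod_{i=1}^d(q^{fi}-1)$. It is
prime to $m$, because $fi\leq dn$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{commutator}]
There is an exact sequence
\[
H_2(\SL_2(\Zbb/M),\Zbb)\to\Gamma(M)/[\Gamma,\Gamma(M)]\to\Gamma^{\mathrm{ab}} .
\]
The first group has order two by \cite{Bey}. The second map is zero, since
$\Gamma(12)\subset[\Gamma,\Gamma]$. So $[\Gamma,\Gamma(M)]$ has index at most two in $\Gamma(M)$.
Consider the surjection
\[
\Gamma(M)\to\Zbb/2,\qquad 1+M\begin{pmatrix}a&b\\c&d\end{pmatrix}\mapsto a+b+c .
\]
Here $a\equiv d\pmod2$. Modulo $2$, conjugation by the two standard generators of $\Gamma$ sends
$(a,b,c)$ to $(a,c,b)$ and to $(a+c,b+c,c)$. The surjection is therefore invariant under conjugation.
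Hence its kernel is $[\Gamma,\Gamma(M)]$, and it contains $\Gamma(2M)$.
\end{proof}

\end{document}
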